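# Coarse thresholds in random geometric graphs are local

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Friedgut's sharp threshold theorem for random geometric graphs on any closed connected manifold or convex body of fixed dimension $d$. A monotone isomorphism-invariant property can fail to have a sharp threshold only at a radius of order $n^{-k/(d(k-1))}$, for an integer $k\ge2$. There it agrees asymptotically with containing a graph from a fixed finite list. For $d\geq 2$ we also show that every threshold window has width $O(n^{-1/d})$, which is optimal on the cube. As an application, we prove the conjectured sharpness of the colouring thresholds of the random Borsuk graph.

## 1. Introduction

Throughout, $M$ is either a compact connected smooth Riemannian manifold without boundary, with its geodesic distance, or a convex body in Euclidean space. Its dimension $d\ge1$ is fixed, and $\mu$ is its normalised volume. Tori, spheres and cubes are the standard examples. The graph $G(n,r)$ is obtained by sampling $x_1,\dots,x_n$ independently from $\mu$ and joining $i$ to $j$ when $\operatorname{dist}(x_i,x_j)\le r$.

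A *property* is a family $\mathcal F_n$ of graphs on $[n]$ that is closed under isomorphism and under adding edges, and contains the complete graph but not the edgeless graph. No relation between different values of $n$ is assumed. The *hitting radius* is
$$R=\min\{r: G(n,r)\in\mathcal F_n\},$$
and $r_n$ denotes a median of $R$. The sequence $(\mathcal F_n)$ *has a threshold* if $\log(R/r_n)$ is tight. It has a *sharp threshold* if $R/r_n\to1$ in probability.

### Previous results

In the Erdős–Rényi graph, every property has a threshold by a theorem of Bollobás and Thomason [4]. Friedgut [9] showed that the threshold is sharp unless the property is approximately local.

For geometric graphs, the existence of thresholds was proved by McColm [14] in dimension one. The problem in higher dimensions (see Perkins [18]) was recently solved by Narayanan [15] for tori, spheres and cubes. Narayanan asked which properties have sharp thresholds, and whether Friedgut's theorem has a geometric counterpart [15, Question 6.2].

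The known general criteria for sharpness in the radius apply only above the connectivity threshold $nr^d\asymp\log n$. McColm treated this range on the interval. On the cube, Goel, Rai and Krishnamachari [10] bounded the length of the window in which the probability of a property rises from $\varepsilon$ to $1-\varepsilon$ by
$$O\big(n^{-1/2}\log^{3/4}n\big)\quad(d=2),\qquad O\big(n^{-1/d}\log^{1/d}n\big)\quad(d\ge3).$$
They gave an example of width $\Omega(n^{-1/d})$. They conjectured that their upper bound is tight for $d\ge3$, and that it can be improved to $O(\sqrt{\log n/n})$ for $d=2$.

Bradonjić and Perkins [5] gave a criterion for sharpness in a different parameter, the intensity of the point process. The difficulty of passing from intensity to radius is why Acitores Montero, Irlbeck, Müller and Stehlík [1] obtained sharp colouring thresholds for the random Borsuk graph only along a set of integers $n$ of density one.

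### New results

For $k\ge2$, put
$$\rho_k=\rho_k(n)=n^{-k/(d(k-1))}.$$
This is the scale at which components with $k$ vertices first appear. A *$k$-pattern* is a nonempty finite graph all of whose components have exactly $k$ vertices. Containment means containment as a subgraph, up to isomorphism.

**Theorem 1.** *A sequence of properties $(\mathcal F_n)$ fails to have a sharp threshold if and only if there are an integer $k\ge2$, a finite nonempty list $\mathcal L$ of $k$-patterns, reals $0<a<b$, and an infinite set $N\subseteq\mathbb N$ such that, for every $s\in[a,b]$,*
$$\mathbb P\Big(\{G(n,s\rho_k)\in\mathcal F_n\}\ \triangle\ \{G(n,s\rho_k)\text{ contains a member of }\mathcal L\}\Big)\to0\quad\text{along }N.\tag{1}$$
*In that case these objects can be chosen so that $r_n\asymp\rho_k$ along $N$. In particular, the threshold is sharp whenever $r_n\ge n^{-1/d-o(1)}$.*

Thus every property that appears at constant or larger average degree has a sharp threshold. The same statement is false in the Erdős–Rényi graph, as triangle containment shows.

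Theorem 1 answers Narayanan's question on these spaces for isomorphism-invariant properties, the class treated in Friedgut's theorem. Narayanan also allows properties that depend on the labels, and for those the conclusion is false. On the torus, "vertices 1 and 2 are at graph distance at most $\log n$" has a coarse threshold at radius of order $1/\log n$.

The proof rests on two quantitative theorems.

**Theorem 2.** *Let $d\ge2$. There is $c=c(M)>0$ such that, for every property and every $t\ge0$,*
$$\mathbb P\big(|R-r_n|\ge tn^{-1/d}\big)\le2e^{-ct}.$$

For fixed $\varepsilon$, the largest possible window on the cube therefore has width $\Theta(n^{-1/d})$. This disproves the conjecture of [10] for $d\ge3$ and proves more than their conjecture for $d=2$.

**Theorem 3.** *Let $d\ge2$ and $\Lambda>0$. Suppose that $0<nr^d\le\Lambda$ and*
$$K:=\frac{\log n}{\log(2+1/(nr^d))}\ge2.$$
*Then, for every property and every $0<w\le1$,*
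$$\mathbb P(R\le r)\,\mathbb P\big(R\ge(1+w)r\big)\le C(M,\Lambda)\,\frac{\log K}{w\,K^{1-1/d}}.$$

At constant average degree, this gives relative width $O((\log n)^{-1+1/d}\log\log n)$. We do not claim that this rate is optimal.

**Corollary 4.** *On every $M$ as above, every sequence of properties has a threshold.*

The random Borsuk graph has $n$ independent uniform points of $S^d$ as vertices. Two points are adjacent when their distance exceeds $\pi-\alpha$. The following was conjectured in [1].

**Corollary 5.** *For $d\ge2$ and $2\le k\le d+1$, having chromatic number greater than $k$ has a sharp threshold in $\alpha$ in the random Borsuk graph.*

### Outline

Almost surely, only two points have a first-order effect on $R$: the endpoints of the edge whose arrival creates the property. Section 3 turns this observation into Theorem 2, using a Poincaré inequality for symmetric functions. This settles the case $nr^d\to\infty$ for $d\ge2$.

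When $nr^d$ is bounded, Section 4 uses the same observation to bound the total influence of the points by $O(K^{1/d}/w)$. Hypercontractivity forces the influence to be at least of order $K/\log K$ inside a threshold window. Comparing these bounds gives Theorem 3.

Section 5 treats dimension one. In the remaining range all components have bounded size, and Section 6 analyses them directly.

## 2. Preliminaries

Constants $c,C>0$ depend only on $M$ unless stated otherwise, and may change between occurrences. We write "whp" for "with probability tending to one".

We use the following standard facts; see [12] for manifolds and [2] for (G2) on convex sets. Balls are open balls in $M$, the function $u$ is Lipschitz, and $u_B$ is its mean on $B$.

* **(G1)** Metric spheres are $\mu$-null, and $cs^d\le\mu(B(x,s))\le Cs^d$ for $0<s\le\operatorname{diam}M$.
* **(G2)** If $B$ is a ball of sufficiently small radius $s$, then $\int_B|u-u_B|\,d\mu\le Cs\int_B|\nabla u|\,d\mu$.
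* **(G3)** If $d\ge2$, then $\|u-u_M\|_2\le C\|\nabla u\|_{2d/(d+2)}$.

It is useful to define $R$ for configurations of any size. Let $\mathcal H$ consist of the members of $\mathcal F_n$ with their isolated vertices deleted. For a finite multiset $\eta$ of points, set
$$R(\eta)=\min_{H\in\mathcal H}\ \min_{\iota:V(H)\hookrightarrow\eta}\ \max_{uv\in E(H)}\operatorname{dist}(\iota u,\iota v),$$
with $\min\emptyset=\infty$. When $|\eta|=n$, this is the hitting radius. Write $\eta+x$ for $\eta$ with $x$ added. Call $x\in\eta$ *pivotal* if its distance to some other point of $\eta$ equals $R(\eta)$.

* **(R1)** Adding points or decreasing distances cannot increase $R$. When $R$ is finite, moving one point by $\delta$ changes it by at most $\delta$. Moving every point by at most $\delta$ changes it by at most $2\delta$.
* **(R2)** If $x$ is not pivotal, then $R$ is locally constant as a function of the position of $x$. Hence $|\nabla_xR|\le\mathbf 1\{x\text{ is pivotal}\}$ almost everywhere. Almost every configuration has at most two pivotal points.
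* **(R3)** If $\operatorname{dist}(x,\eta)\ge s$, then $\min\{R(\eta+x),s\}=\min\{R(\eta),s\}$.

Statement (R1) is immediate. For (R2), a finite $R$ is continuous and always equals one of the pairwise distances, and these distances are almost surely distinct by (G1). Statement (R3) holds because the graphs in $\mathcal H$ have no isolated vertices. By (G1), the hitting radius also has no atoms.

## 3. A Poincaré inequality for symmetric functions

**Theorem 6.** *Let $d\ge2$. Every Lipschitz function $f:M^n\to\mathbb R$ that is invariant under permuting its arguments satisfies*
$$\operatorname{Var}f\le Cn^{-2/d}\ \mathbb E\Big(\sum_{i=1}^n|\nabla_if|\Big)^2.$$

Let $\mathbb E_i$ denote integration over $x_i$, and put $D_i=\mathrm{Id}-\mathbb E_i$. The $D_i$ are commuting orthogonal projections on $L^2(\mu^n)$. Their sum $L=\sum_iD_i$ is the degree operator of the Efron–Stein decomposition [7]. Its spectrum lies in $\{0,1,\dots,n\}$, and its kernel consists of the constants. Put
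$$\sigma_i(h)=\big(\mathbb E_i(D_ih)^2\big)^{1/2}.$$
This function does not depend on $x_i$. The key step is that symmetry controls all the $\sigma_i(h)$ at once.

**Lemma 7.** *If $h\in L^2(\mu^n)$ is symmetric, then $\|\max_i\sigma_i(h)\|_2\le\sqrt{3/n}\,\|Lh\|_2$.*

*Proof.* For $y\in M^{n-1}$, let
$$\Psi(y)=h(\cdot,y)-\int h(x,y)\,d\mu(x)\in L^2(\mu).$$
Write $x^{-i}$ for $x$ with its $i$th coordinate deleted. The function $\Psi$ is symmetric, and $\sigma_i(h)=\|\Psi(x^{-i})\|$.

Fix $j\ge2$. Given all coordinates other than $x_1$ and $x_j$, the vectors $\Psi(x^{-1})$ and $\Psi(x^{-j})$ are independent and identically distributed. Therefore
$$\mathbb E(\sigma_j-\sigma_1)^2\le\mathbb E\|\Psi(x^{-j})-\Psi(x^{-1})\|^2=2\|D_jD_1h\|_2^2.$$
Since $\max_i\sigma_i\le\sigma_1+(\sum_{j\ge2}(\sigma_j-\sigma_1)^2)^{1/2}$, we obtain
$$\|\max_i\sigma_i\|_2\le\|D_1h\|_2+\Big(2\sum_{j\ge2}\|D_jD_1h\|_2^2\Big)^{1/2}\le\Big(3\sum_{j\ge1}\|D_jD_1h\|_2^2\Big)^{1/2}.$$
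Finally, $\|Lh\|_2^2=\sum_{i,j}\|D_jD_ih\|_2^2=n\sum_j\|D_jD_1h\|_2^2$ by symmetry. ∎

*Proof of Theorem 6.* For Lipschitz $u$ on $M$, (G3) and Hölder's inequality give
$$\|u-u_M\|_2\le C\|\nabla u\|_1^{2/d}\|\nabla u\|_2^{1-2/d}\le Cn^{-1/d}\big(\sqrt n\,\|\nabla u\|_1+\|\nabla u\|_2\big).\tag{2}$$
Let $h$ be the mean-zero solution of $Lh=f-\mathbb Ef$. It is symmetric because $L$ commutes with permutations. Applying (2) in each coordinate,
$$\begin{aligned}\operatorname{Var}f&=\sum_i\langle D_if,D_ih\rangle\le\sum_i\mathbb E[\sigma_i(f)\sigma_i(h)]\\&\le Cn^{-1/d}\Big(\sqrt n\sum_i\mathbb E\big[\sigma_i(h)\,\mathbb E_i|\nabla_if|\big]+\sum_i\mathbb E\big[\sigma_i(h)\,(\mathbb E_i|\nabla_if|^2)^{1/2}\big]\Big).\end{aligned}$$

Put $\Sigma=\sum_i|\nabla_if|$. Since $\sigma_i(h)$ does not depend on $x_i$, we may remove $\mathbb E_i$ from the first sum. By Lemma 7, the first term in the large parentheses is then at most
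$$\sqrt n\,\mathbb E\big[\Sigma\max_i\sigma_i(h)\big]\le\sqrt3\,\|\Sigma\|_2\|Lh\|_2.$$
By Cauchy–Schwarz, the second is at most $\|\Sigma\|_2\langle h,Lh\rangle^{1/2}\le\|\Sigma\|_2\|Lh\|_2$. As $\|Lh\|_2^2=\operatorname{Var}f$, the theorem follows. ∎

*Proof of Theorem 2.* We use the iteration of Gromov and Milman [11]. Let $y\ge r_n$ and $\delta=An^{-1/d}$, where $A$ is a large constant. Put
$$f=\min\{1,(R-y)_+/\delta\}.$$
Then $\operatorname{Var}f\ge\mathbb P(f=0)\mathbb P(f=1)\ge\frac12\mathbb P(R\ge y+\delta)$. On the other hand, (R2) and Theorem 6 give
$$\operatorname{Var}f\le4CA^{-2}\,\mathbb P(y<R<y+\delta).$$
For $A^2\ge8C$, it follows that $\mathbb P(R\ge y+\delta)\le\frac12\mathbb P(R\ge y)$. The same argument applies below the median. Hence $\mathbb P(|R-r_n|\ge j\delta)\le2^{-j}$ for every integer $j\ge0$. ∎

## 4. Bounded average degree: proof of Theorem 3

In this section, constants may also depend on $\Lambda$. We may assume that $w\ge1/K$ and that $K$ exceeds any fixed constant, since otherwise the claim is trivial for large $C$. Put $\lambda=nr^d$. The definition of $K$ gives
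$$n^{1/K}=2+1/\lambda,\qquad n^{-1/K}\le\lambda\le(2\Lambda+1)n^{-1/K},\qquad n\ge2^K.\tag{3}$$
In particular, $n$ is large.

Let $\phi$ equal $1$ on $[0,r]$, equal $0$ on $[(1+w)r,\infty]$, and be linear in between. Put $f=\phi\circ R$. Adding points cannot decrease $f$.

Let $\mathcal P_t$ be a Poisson process with intensity measure $t\mu$, and write $\mathcal P=\mathcal P_n$. Each of the events $|\mathcal P|\ge n$ and $|\mathcal P|\le n$ has probability at least $1/3$. So (R1) gives
$$\operatorname{Var}f(\mathcal P)\ge\tfrac19\,\mathbb P(R\le r)\,\mathbb P(R\ge(1+w)r),\tag{4}$$
where the right side refers to the original $n$-point model. It remains to bound this variance.

Define the total influence
$$I(t)=t\int\mathbb E\big[f(\mathcal P_t+x)-f(\mathcal P_t)\big]\,d\mu(x).$$
We use two standard identities [13, Chapters 4 and 19]. The first is $I(t)=t\frac{d}{dt}\mathbb Ef(\mathcal P_t)$. The second is the Mecke formula: for $F\ge0$,
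$$\mathbb E\sum_{x\in\mathcal P_t}F(x,\mathcal P_t)=t\int\mathbb EF(x,\mathcal P_t+x)\,d\mu(x).$$

### 4.1. Bounding the influence

The next lemma compares two kinds of pivotality, in the spirit of Aizenman and Grimmett [3]. A point that affects $f$ can be moved a short distance to a position where it is isolated, and it must be pivotal somewhere on the way.

**Lemma 8.** *For $n/2\le t\le n$, we have $I(t)\le I_*:=CK^{1/d}/w$, where $C\ge1$.*

*Proof.* Let $V=\{x:\operatorname{dist}(x,\mathcal P_t)\ge2r\}$. Put $\ell=AK^{1/d}r$ for a large constant $A$. By (3), $\ell$ is small. Cover $M$ by the balls of radius $\ell$ centred at a maximal $\ell$-separated set. By (G1) and (3), these balls have bounded overlap and number at most $n^2$. We claim that, with probability at least $1-1/n$,
$$\mu(V\cap B)\ge c\mu(B)\quad\text{for every ball }B\text{ of the cover}.\tag{5}$$

Fix $B=B(z,\ell)$, and take a maximal $8r$-separated set $y_1,\dots,y_m$ in $B(z,\ell/2)$. Then $m\ge c(\ell/r)^d=cA^dK$, and the balls $B(y_i,4r)$ are disjoint. If $B(y_i,4r)$ contains no point of $\mathcal P_t$, then $B(y_i,2r)\subseteq V\cap B$.

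The balls $B(y_i,4r)$ are occupied independently. Since $\lambda\le\Lambda$, each is occupied with probability at most
$$1-e^{-C\lambda}\le(2+1/\lambda)^{-c_1}=n^{-c_1/K}$$
for a constant $c_1>0$. Choose a constant $\gamma\in(0,1/2)$ such that every $m$-set has at most $2^{c_1m/4}$ subsets of size at most $\gamma m$. As $2\le n^{1/K}$, the probability that at most $\gamma m$ balls are empty is at most
$$2^{c_1m/4}\,n^{-c_1m/(2K)}\le n^{-c_1m/(4K)}\le n^{-3},$$
provided $A$ is large. If more than $\gamma m$ are empty, then $\mu(V\cap B)\ge c\gamma mr^d\ge c\mu(B)$. A union bound proves (5).

Now put $u(x)=f(\mathcal P_t+x)-f(\mathcal P_t)\in[0,1]$. This function is Lipschitz, and it vanishes on $V$ by (R3). By (G2),
$$\mu(V\cap B)\,u_B\le\int_B|u-u_B|\,d\mu\le C\ell\int_B|\nabla u|\,d\mu.$$
On the event (5), summing over the cover gives $\int u\,d\mu\le C\ell\int|\nabla u|\,d\mu$. The complementary event contributes at most $1$ to $I(t)$. By (R2),
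$$I(t)\le1+\frac{C\ell}{wr}\cdot t\int\mathbb P(x\text{ is pivotal in }\mathcal P_t+x)\,d\mu(x).$$
By the Mecke formula, $t$ times the last integral is the expected number of pivotal points of $\mathcal P_t$. This is at most $2$. ∎

Note that $1\le I_*\le C\log^2n$.

### 4.2. Approximation by a function of a small region

**Lemma 9.** *There is a set $S\subseteq M$, a union of at most $n^{1/4}$ sets of diameter at most $r$, such that $Y=\mathbb E[f(\mathcal P)\mid\mathcal P\cap S]$ satisfies*
$$\|f(\mathcal P)-Y\|_2^2\le CI_*\frac{\log K}{K}.$$

*Proof.* We encode the process by independent bits and then follow the proof of Friedgut's junta theorem [8].

*Step 1: cells.* Take the Voronoi partition of a maximal $r/(2K^2)$-separated set. Its cells $Q$ have diameter at most $r/K^2$ and measure of order $(r/K^2)^d$. The counts $Z_Q=|\mathcal P\cap Q|$ are independent Poisson variables. By (3), their means satisfy
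$$cK^{-2d}n^{-1/K}\le p_Q\le n^{-1/K}\le1/2,$$
and there are at most $n^2$ cells. The function $g_0(Z)=\mathbb E[f(\mathcal P)\mid Z]$ is increasing in each count. By (R1),
$$|f(\mathcal P)-g_0(Z)|\le\frac{2}{wK^2}\le\frac2K.\tag{6}$$

*Step 2: bits.* For each pair $b=(Q,j)$ with $j\ge1$, take an independent bit $\xi_b$ with
$$\mathbb P(\xi_b=1)=q_b:=\mathbb P(Z_Q\ge j\mid Z_Q\ge j-1).$$
Realise $Z_Q$ as the length of the initial run of ones in $\xi_{(Q,1)},\xi_{(Q,2)},\dots$. Then place that many independent uniform points in $Q$. The bound $\mathbb P(Z_Q\ge j)\le p_Q^j/j!$ implies $q_b\ge p_Q/(ej)$ and $1-q_b\ge1/e$.

Retain only the bits with $j\le\lceil3K\rceil$, and let $g$ be the conditional expectation of $g_0(Z)$ given those bits. They determine $Z$ unless some count is at least $\lceil3K\rceil$. Hence
$$\|g-g_0\|_2^2\le n^2\cdot n^{-3}=1/n.\tag{7}$$
Both outcomes of each retained bit have probability at least $q:=cK^{-2d-1}n^{-1/K}$.

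Let $\Delta_bg\in[0,1]$ be the change in $g$ when $\xi_b$ is switched from $0$ to $1$, and put $\iota_b=\mathbb E\Delta_bg=\mathbb E\Delta_bg_0$. We claim that
$$\sum_bq_b\iota_b\le eI_*.\tag{8}$$
Let $\delta_{Q,i}\ge0$ be the mean increase in $g_0$ when the count in $Q$ is changed from $i-1$ to $i$. If $Z_Q\ge j$, switching off the bit $b=(Q,j)$ reduces the count to $j-1$. Otherwise it has no effect. Thus
$$q_b\iota_b=\sum_{i\ge j}\mathbb P(Z_Q\ge i)\,\delta_{Q,i}.$$
Summing over $j$ gives at most
$$\sum_{i\ge1}i\,\mathbb P(Z_Q\ge i)\,\delta_{Q,i}\le ep_Q\sum_{i\ge1}\mathbb P(Z_Q=i-1)\,\delta_{Q,i}=en\int_Q\mathbb E[f(\mathcal P+x)-f(\mathcal P)]\,d\mu(x).$$
Summing over $Q$ and using Lemma 8 proves (8).

*Step 3: hypercontractivity.* On our product of bits, every polynomial $v$ of degree at most $D$ satisfies $\|v\|_4^2\le(3/\sqrt q)^D\|v\|_2^2$ [16, Theorem 10.21]. By duality, the part of degree at most $D$ of any function $v$ satisfies
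$$\|v^{\le D}\|_2^2\le(3/\sqrt q)^D\|v\|_{4/3}^2.\tag{9}$$
By (3), $\log(3/\sqrt q)\le C(\log K/K)\log n$. Therefore $1/q\le n^{1/16}$, and we can choose an integer $D\ge cK/\log K$ with $(3/\sqrt q)^D\le n^{1/32}$.

Let $J$ be the set of retained bits with $\iota_b\ge n^{-1/8}$. By (8), $|J|\le eI_*n^{1/8}/q\le n^{1/4}$.

Write $\hat g(\beta)$ for the coefficients of $g$ in the orthonormal product basis, indexed by sets $\beta$ of bits. Then
$$\sum_\beta|\beta|\,\hat g(\beta)^2=\sum_bq_b(1-q_b)\|\Delta_bg\|_2^2\le eI_*.$$
For $b\notin J$, apply (9) to $\Delta_bg$, which takes values in $[0,1]$. This gives
$$\sum_{\beta\ni b,\ |\beta|\le D}\hat g(\beta)^2\le q_b\|(\Delta_bg)^{\le D}\|_2^2\le n^{1/32}q_b\iota_b^{3/2}\le n^{-1/32}q_b\iota_b.$$
Consequently,
$$\|g-\mathbb E[g\mid\xi_J]\|_2^2=\sum_{\beta\not\subseteq J}\hat g(\beta)^2\le\frac{eI_*}{D}+\frac{eI_*}{n^{1/32}}\le CI_*\frac{\log K}K.\tag{10}$$

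Let $S$ be the union of the cells that have a bit in $J$. Given $\mathcal P\cap S$, the bits of those cells give no further information about $\mathcal P$. So $Y$ is at least as close to $f(\mathcal P)$ in $L^2$ as $\mathbb E[g\mid\xi_J]$ is. Now combine (6), (7) and (10). ∎

### 4.3. Moving the region off itself

The space $M$ need not have any symmetries. The next lemma shows that approximate symmetries suffice.

**Lemma 10.** *There is a coupling of $\mathcal P$ with a process $\mathcal P'$ of the same law such that $\mathcal P\cap S$ and $\mathcal P'\cap S$ are independent and*
$$\mathbb E|f(\mathcal P)-f(\mathcal P')|\le CI_*\delta,\qquad\text{where }\delta=n^{-1/(4d)}.$$

*Proof for a manifold.* There are finitely many smooth divergence-free vector fields $W_1,\dots,W_m$ that span every tangent space. Indeed, in a chart where $d\mu=\omega\,dx$, the field $\omega^{-1}((\partial_jh)\partial_i-(\partial_ih)\partial_j)$ is divergence-free for every compactly supported smooth $h$. Since $d\ge2$, such fields span any given tangent space. Compactness gives a finite family.

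For $z\in\mathbb R^m$ with $|z|\le\delta$, let $\psi_z$ be the time-one flow of $\sum_jz_jW_j$. It preserves $\mu$, and both it and its inverse are $(1+C\delta)$-Lipschitz.

For each $x$, the map $z\mapsto\psi_z(x)$ is a submersion at $0$. So there are $d$ coordinates of $z$ in which, with the others fixed, this map is injective near $0$ with Jacobian bounded below. By compactness, the neighbourhood and the bound can be taken uniform in $x$. If $z$ is uniform in the ball of radius $\delta$, Fubini's theorem therefore gives
$$\mathbb P\big(\operatorname{dist}(\psi_z(x),y)\le3r\big)\le C(r/\delta)^d\qquad(x,y\in M).$$
Choose one point in each of the sets that make up $S$. A union bound over pairs of these points gives
$$\mathbb P(\psi_z(S)\cap S\ne\emptyset)\le Cn^{1/2}(r/\delta)^d\le Cn^{-1/4}<1.$$

Fix $z$ with $\psi_z(S)\cap S=\emptyset$, and put $\mathcal P'=\psi_z^{-1}(\mathcal P)$. The required independence follows from this disjointness. The values $R(\mathcal P)$ and $R(\mathcal P')$ are within a factor $1+C\delta$ of each other. Hence $|f(\mathcal P)-f(\mathcal P')|\le C\delta/w\le CI_*\delta$.

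*Proof for a convex body.* Regard $f$ as a translation-invariant function of finite subsets of $\mathbb R^d$. Assume that $M$ contains the ball of radius $a>0$ about the origin. The difference set $S-S$ has volume at most $Cn^{1/2}r^d\le Cn^{-1/2}$, while a ball of radius $a\delta$ has volume of order $n^{-1/4}$. So there is $z$ with $|z|\le a\delta$ and $(S+z)\cap S=\emptyset$.

Let $\Pi$ be a Poisson process on $\mathbb R^d$ of intensity $n/\operatorname{vol}(M)$. Put $\mathcal P=\Pi\cap M$ and $\mathcal P'=(\Pi-z)\cap M$. Again the required independence holds.

By convexity, $M_0=(1-\delta)M$ lies in both $M$ and $M+z$. Thus $f(\Pi\cap M_0)\le\min\{f(\mathcal P),f(\mathcal P')\}$. Dilating $\Pi\cap M_0$ by $(1-\delta)^{-1}$ cannot increase $f$, and produces a copy of $\mathcal P_t$ with $t=(1-\delta)^dn$. By Lemma 8,
$$\mathbb E|f(\mathcal P)-f(\mathcal P')|\le2\big(\mathbb Ef(\mathcal P_n)-\mathbb Ef(\mathcal P_t)\big)=2\int_t^nI(s)\,\frac{ds}s\le CI_*\delta.\qquad∎$$

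*Completion of the proof of Theorem 3.* Put $Y'=\mathbb E[f(\mathcal P')\mid\mathcal P'\cap S]$. Then $Y$ and $Y'$ are independent and identically distributed, so
$$\sqrt{2\operatorname{Var}Y}=\|Y-Y'\|_2\le2\|f(\mathcal P)-Y\|_2+\|f(\mathcal P)-f(\mathcal P')\|_2.$$
We have $0\le f\le1$ and $\delta\le2^{-K/(4d)}$. Lemmas 9 and 10 therefore give
$$\operatorname{Var}f(\mathcal P)=\operatorname{Var}Y+\|f(\mathcal P)-Y\|_2^2\le CI_*\frac{\log K}K\le\frac{C\log K}{wK^{1-1/d}}.$$
Together with (4), this proves the theorem. ∎

## 5. Coarse thresholds require polynomially small degree

Call a sequence $r=r(n)$, defined for infinitely many $n$, a *coarse scale* if there are fixed $\varepsilon,w\in(0,1]$ such that
$$\mathbb P(R\le r)\ge\varepsilon\qquad\text{and}\qquad\mathbb P(R\ge(1+w)r)\ge\varepsilon\tag{11}$$
for all those $n$. If the threshold is not sharp, there is a coarse scale with $r\asymp r_n$.

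**Proposition 11.** *In every dimension $d\ge1$, each coarse scale satisfies $nr^d\le n^{-\gamma}$ for some $\gamma>0$ and all large $n$.*

*Proof for $d\ge2$.* By Theorem 2, $nr^d$ is bounded. By Theorem 3, $K$ is then bounded. The claim follows from $2+1/(nr^d)=n^{1/K}$.

*Proof for $d=1$.* We may assume that $M$ is a circle or an interval of length one. Following McColm [14], we use the independence of the gaps between points.

For $y\in(0,\infty)^n$, let $T(y)$ be the hitting radius of $n$ points on a circle with consecutive gaps $y_1,\dots,y_n$. Let $T'(y)$ be the hitting radius of $n$ points on a line with gaps $y_1,\dots,y_{n-1}$. Both functions are built from sums $\sum_{i\in J}y_i$ by finitely many maxima and minima. Thus they are increasing and homogeneous, and near almost every point they equal one such sum. The function $T$ is invariant under cyclic shifts.

Let $X_0,\dots,X_n$ be independent standard exponential variables, and put $X=(X_1,\dots,X_n)$. On the circle, $R$ has the law of $T(X)/\sum_{i\ge1}X_i$. On the interval, it has the law of $T'(X)/\sum_{i\ge0}X_i$. Write $U$ for $T(X)$ or $T'(X)$, respectively. By the law of large numbers, after decreasing $\varepsilon$ and $w$, there is $\lambda\asymp nr$ such that, for large $n$,
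$$\mathbb P(U\le\lambda)\ge\varepsilon,\qquad\mathbb P(U\ge(1+w)\lambda)\ge\varepsilon.\tag{12}$$
The Poincaré inequality for exponential variables states that $\operatorname{Var}u\le\mathbb E\sum_iX_i(\partial_iu)^2$. It gives $\operatorname{Var}\sqrt U\le1/4$. By (12), $\lambda$ is therefore bounded, say by $\Lambda$.

We next reduce the interval to the circle. If $X_n>3\Lambda$, then $\min\{T(X),3\Lambda\}=\min\{T'(X),3\Lambda\}$. Also, $T'(X)$ is independent of $X_n$. For every cyclically invariant event $\mathcal A$,
$$\mathbb P(\mathcal A\mid X_n>3\Lambda)=\mathbb E\Big[\mathbf 1_{\mathcal A}\cdot\frac{e^{3\Lambda}}n\,\#\{i\in[n]:X_i>3\Lambda\}\Big]=\mathbb P(\mathcal A)+o(1).$$
So, after halving $\varepsilon$, we may assume (12) with $U=T(X)$ in both cases.

Suppose the proposition fails. Then $\lambda=n^{-o(1)}$ along a subsequence. Put $\delta=\lambda/\log^2n$ and
$$u=\log T(X_1+\delta,\dots,X_n+\delta).$$
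With $m=\lceil\log n\rceil$, the probability that some $m$ cyclically consecutive gaps sum to at most $\Lambda$ is at most $n\Lambda^m/m!=o(1)$. Outside this event, $T(X)\le\lambda$ implies $e^u\le\lambda+\delta\log n=(1+o(1))\lambda$. We always have $e^u\ge T(X)$. By (12), $\operatorname{Var}u$ is bounded away from zero.

Write $X_i=h(\zeta_i)$, where the $\zeta_i$ are independent standard Gaussians and $h=-\log(1-\Phi)$. Here $\Phi$ and $\varphi$ are the Gaussian distribution function and density. The usual tail estimates give
$$\begin{aligned}h'(x)&\le C(1+x),&h(x)&\ge c(1+x^2)&&(x\ge0),\\h'(x)&\le2\varphi(x),&h(x)&\ge c\varphi(x)/(1+|x|)&&(x<0).\end{aligned}$$
Hence $h'/(h+\delta)\le A:=C\sqrt{\log(1/\delta)}$ everywhere.

As a function of $\zeta$, the variable $u$ therefore has nonnegative partial derivatives whose sum is at most $A$. Cyclic symmetry gives $\|\partial_iu\|_1\le A/n$ and $\|\partial_iu\|_2\le A/\sqrt n$. The Gaussian form of Talagrand's inequality [19, 6] states that
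$$\operatorname{Var}u\le C\sum_i\frac{\|\partial_iu\|_2^2}{1+\log(\|\partial_iu\|_2/\|\partial_iu\|_1)}.$$
The function $x^2/(1+\log(x/y))$ is increasing in both variables on $x\ge y>0$. So $\operatorname{Var}u\le CA^2/\log n\to0$, a contradiction. ∎

## 6. The sparse regime and the proof of Theorem 1

Suppose that $nr^d\to0$. For $j\ge2$, put
$$m_j=n^jr^{d(j-1)}=(r/\rho_j)^{d(j-1)}.$$
For a connected graph $H$, let $N_H$ be the number of components of $G(n,r)$ isomorphic to $H$. The next lemma is standard in Euclidean space [17, Chapter 3].

**Lemma 12.** *Fix $j\ge2$. There are constants $c_H\ge0$, indexed by the connected $j$-vertex graphs up to isomorphism, with $c_H>0$ for the complete graph, such that the following hold.*

1. *If $m_j\to0$, then whp every component has fewer than $j$ vertices.*
2. *If $m_j\to\infty$, then $N_H/m_j\to c_H$ in probability.*
3. *If $m_j\to m\in(0,\infty)$, then the $N_H$ converge jointly to independent Poisson variables with means $c_Hm$.*

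*Proof.* Rescale by $1/r$ around the first point, using normal coordinates if $M$ is a manifold. By dominated convergence, $j$ random points induce a graph isomorphic to $H$ with probability $(j!\,c_H+o(1))r^{d(j-1)}$. Here $c_H$ is proportional to the volume of the set of $(y_2,\dots,y_j)\in(\mathbb R^d)^{j-1}$ for which $0,y_2,\dots,y_j$ induce a copy of $H$ at radius one. This volume is positive for the complete graph.

A connected graph with at least $j$ vertices has a connected induced subgraph with exactly $j$ vertices. So the first moment gives part 1.

Now fix $t$ disjoint $j$-sets of indices and connected $j$-vertex graphs $H_1,\dots,H_t$. The events that these sets induce the respective graphs are independent. The probability that they all occur and two of the sets are joined by an edge is $O(r^{d(j-1)t+d})$. Given these $tj$ points, the probability that another point is adjacent to one of them is $O(nr^d)=o(1)$.

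Hence the expected number of ordered $t$-tuples of distinct components of these types is $(\prod_ic_{H_i}+o(1))m_j^t$. Chebyshev's inequality gives part 2, and the method of factorial moments gives part 3. ∎

**Lemma 13.** *Fix $0<s<s'$ and $j\ge2$, and suppose that $m_j\to\infty$. Let $G$ and $G'$ have the laws of $G(n,sr)$ and $G(n,s'r)$. Then whp the union of the $j$-vertex components of $G$ is contained in the union of the $j$-vertex components of $G'$.*

*Proof.* Apply part 2 of Lemma 12. For each type $H$ with $c_H>0$, whp $G'$ has more components of that type than $G$, with a surplus of order $m_j$. The components of $G$ whose type has $c_H=0$ number $o(m_j)$ whp. Embed these in the surplus complete components of $G'$. ∎

We will use this together with a simple observation. If $G$ and $G'$ both have $n$ vertices, and $G'$ contains $G$ with its isolated vertices deleted, then $G'$ contains $G$.

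*Proof of Theorem 1.* Suppose first that (1) holds. By Lemma 12, the probability that $G(n,a\rho_k)$ contains a member of $\mathcal L$ is bounded away from zero, since enough complete $k$-vertex components suffice. The probability that $G(n,b\rho_k)$ has no component with at least $k$ vertices is also bounded away from zero. Thus $\mathbb P(R\le a\rho_k)$ and $\mathbb P(R>b\rho_k)$ are bounded away from zero along $N$, and the threshold is not sharp.

Conversely, let $r$ be any coarse scale, with constants $\varepsilon,w$ as in (11). We pass to subsequences freely.

*Step 1: the location.* By Proposition 11, $m_j=n(nr^d)^{j-1}\to0$ for all sufficiently large $j$. On the other hand, $m_2$ is bounded away from zero, since $G(n,r)$ has an edge with probability at least $\varepsilon$. Pass to a subsequence on which every $m_j$ converges in $[0,\infty]$. Let $k\ge2$ be the largest index with a nonzero limit. Since $m_{j+1}/m_j\to0$, we have $m_j\to\infty$ for $2\le j<k$.

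Suppose that $m_k\to\infty$ too. Let $G$ and $G'$ be independent copies of $G(n,r)$ and $G(n,(1+w/2)r)$. By Lemmas 12 and 13, whp $G'$ contains $G$. But (11) gives $\mathbb P(G\in\mathcal F_n,\ G'\notin\mathcal F_n)\ge\varepsilon^2$, a contradiction. Therefore
$$r/\rho_k\to s_0\in(0,\infty).\tag{13}$$
Put $s_1=(1+w)s_0$ and $G_s=G(n,s\rho_k)$. For each $s\in(s_0,s_1)$ and all large $n$, (11) gives
$$\varepsilon\le\mathbb P(G_s\in\mathcal F_n)\le1-\varepsilon.\tag{14}$$

*Step 2: a conditional zero–one law.* Let $\Gamma(G)$ be the isomorphism type of the union of the components of $G$ with at least $k$ vertices. Let $\mathcal T$ be the countable set of finite disjoint unions of connected $k$-vertex graphs $H$ with $c_H>0$, including the empty union. By Lemma 12, for every $s>0$, the law of $\Gamma(G_s)$ converges to a probability law on $\mathcal T$ that gives every element positive mass. For $\Gamma\in\mathcal T$ and large $n$, put
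$$\pi_n(s,\Gamma)=\mathbb P\big(G_s\in\mathcal F_n\mid\Gamma(G_s)=\Gamma\big).$$

Suppose that $s<s'$ and that $\Gamma'\in\mathcal T$ contains $\Gamma$. Sample $G_s$ and $G_{s'}$ independently, conditioned on $\Gamma(G_s)=\Gamma$ and $\Gamma(G_{s'})=\Gamma'$. The conditioning events have probability bounded away from zero, so Lemma 13 still applies for $2\le j<k$. Thus whp $G_{s'}$ contains $G_s$, and
$$\pi_n(s,\Gamma)\big(1-\pi_n(s',\Gamma')\big)\to0.\tag{15}$$

By a diagonal argument, we may assume that $\pi_n(s,\Gamma)$ converges for every rational $s>0$ and every $\Gamma\in\mathcal T$. Let $N$ be the resulting subsequence, and define
$$\tau(\Gamma)=\inf\{s\in\mathbb Q_{>0}:\lim\pi_n(s,\Gamma)>0\}\in[0,\infty].$$
By (15), for every real $s>0$,
$$\begin{aligned}\pi_n(s,\Gamma)&\to0&&\text{if }s<\tau(\Gamma),\\\pi_n(s,\Gamma')&\to1&&\text{if }s>\tau(\Gamma)\text{ and }\Gamma'\text{ contains }\Gamma.\end{aligned}\tag{16}$$

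*Step 3: a finite list.* Let $\mathcal U=\{\Gamma\in\mathcal T:\tau(\Gamma)<s_1\}$. Identify each member of $\mathcal T$ with its vector of component counts. Dickson's lemma says that every subset of $\mathbb Z_{\ge0}^h$ has finitely many minimal elements. Hence there is a finite set $\mathcal L\subseteq\mathcal U$ such that every member of $\mathcal U$ contains a member of $\mathcal L$. Choose $a<b$ in $(s_0,s_1)$ with $a>\tau(\Gamma)$ for all $\Gamma\in\mathcal L$.

Fix $s\in[a,b]$ and $\Gamma\in\mathcal T$. If $\Gamma$ contains a member of $\mathcal L$, then $\pi_n(s,\Gamma)\to1$ by (16). Otherwise $\Gamma\notin\mathcal U$, so $\tau(\Gamma)\ge s_1>s$ and $\pi_n(s,\Gamma)\to0$.

The graph $G_s$ contains a member of $\mathcal L$ exactly when $\Gamma(G_s)$ does. Since the law of $\Gamma(G_s)$ converges, (1) follows. By (14), $\mathcal L$ is nonempty and does not include the empty union, so it is a list of $k$-patterns.

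Finally, if the threshold is not sharp, we may start from a coarse scale $r\asymp r_n$. Then (13) gives $r_n\asymp\rho_k$ along $N$. This is impossible if $r_n\ge n^{-1/d-o(1)}$. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 4.* Suppose that $\log(R/r_n)$ is not tight. Then, along a subsequence, there are radii $r,r'$ with $r'/r\to\infty$ such that $\mathbb P(R\le r)$ and $\mathbb P(R\ge r')$ are bounded away from zero. Every sequence between $r$ and $r'/2$ is a coarse scale.

By (13), every coarse scale has a subsequence of order $\rho_k$ for some $k$. Pass to such a subsequence for $r$. Then $r\cdot\min\{\log n,\ r'/(2r)\}$ is a coarse scale with no subsequence of order $\rho_j$ for any $j$. This is a contradiction. ∎

*Proof of Corollary 5.* In the Borsuk graph, $x$ and $y$ are adjacent when $\operatorname{dist}(x,-y)<\alpha$. Define $R$ and pivotality as in Section 2, with $\operatorname{dist}(x,-y)$ in place of $\operatorname{dist}(x,y)$. Then (R1) and (R2) still hold, and (R3) holds with $\operatorname{dist}(x,-\eta)$ in place of $\operatorname{dist}(x,\eta)$.

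The proof of Theorem 2 is unchanged. The proof of Theorem 3 needs two changes. In Lemma 8, define $V$ and the occupied balls using $-\mathcal P_t$, which has the same law as $\mathcal P_t$. In Lemma 10, take the $W_j$ to be infinitesimal rotations, so that $\psi_z$ preserves $R$ exactly.

Proposition 11 therefore holds for the Borsuk graph when $d\ge2$. By [1, Theorem 2], this graph is whp bipartite for $\alpha\le cn^{-1/d}$. So for $k\ge2$, the median hitting value of $\alpha$ for chromatic number greater than $k$ is at least $cn^{-1/d}$ for large $n$. No coarse scale is this large, and the threshold is sharp. ∎

## References

1. Á. Acitores Montero, M. Irlbeck, T. Müller and M. Stehlík, Thresholds for colouring the random Borsuk graph, arXiv:2603.05467 (2026).
2. G. Acosta and R. Durán, An optimal Poincaré inequality in $L^1$ for convex domains, *Proc. Amer. Math. Soc.* 132 (2004).
3. M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, *J. Stat. Phys.* 63 (1991).
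4. B. Bollobás and A. Thomason, Threshold functions, *Combinatorica* 7 (1987).
5. M. Bradonjić and W. Perkins, On sharp thresholds in random geometric graphs, *APPROX/RANDOM* (2014), arXiv:1308.1084.
6. D. Cordero-Erausquin and M. Ledoux, Hypercontractive measures, Talagrand's inequality, and influences, in *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 2050 (2012).
7. B. Efron and C. Stein, The jackknife estimate of variance, *Ann. Statist.* 9 (1981).
8. E. Friedgut, Boolean functions with low average sensitivity depend on few coordinates, *Combinatorica* 18 (1998).
9. E. Friedgut, Sharp thresholds of graph properties, and the $k$-SAT problem (with an appendix by J. Bourgain), *J. Amer. Math. Soc.* 12 (1999).
10. A. Goel, S. Rai and B. Krishnamachari, Monotone properties of random geometric graphs have sharp thresholds, *Ann. Appl. Probab.* 15 (2005).
11. M. Gromov and V. Milman, A topological application of the isoperimetric inequality, *Amer. J. Math.* 105 (1983).
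12. E. Hebey, *Nonlinear Analysis on Manifolds: Sobolev Spaces and Inequalities*, Courant Lecture Notes 5 (1999).
13. G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).
14. G. McColm, Threshold functions for random graphs on a line segment, *Combin. Probab. Comput.* 13 (2004).
15. B. Narayanan, Thresholds for geometric graphs, arXiv:2605.21480 (2026).
16. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press (2014).
17. M. Penrose, *Random Geometric Graphs*, Oxford University Press (2003).
18. W. Perkins, Searching for (sharp) thresholds in random structures: where are we now?, arXiv:2401.01800 (2024).
19. M. Talagrand, On Russo's approximate zero-one law, *Ann. Probab.* 22 (1994).
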